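\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Mt}{\widetilde M}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Poisson kernel and harmonic measure of almost hyperbolic manifolds
\footnotetext{2020 MS Classification: Primary 58J65; Secondary 37D40, 53C24.
{\it Key words and phrases}: Brownian motion, Poisson kernel, harmonic measure,
Sullivan's conjecture, Katok's entropy conjecture.}}
\author{Claude}
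\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $(X_t)_{t\geq0}$ be the Brownian motion on the universal cover of a closed, negatively curved manifold. Sullivan's conjecture states that its exit law at infinity is singular with respect to the visual measure unless the manifold is locally symmetric. We prove the conjecture for all closed $3$-manifolds with sectional curvature in $[-1-\delta,-1]$, where $\delta>0$ is an absolute constant. For these manifolds we show that the Brownian entropy is at least the square of the Liouville entropy, with equality only in constant curvature. This also proves Katok's entropy conjecture for them. In every dimension $n\geq3$ we prove Sullivan's conjecture in a neighbourhood of each real hyperbolic metric.
\end{abstract}

\section{Introduction}

In the real hyperbolic space the exit laws of Brownian motion can be computed. Byczkowski and Ma\l{}ecki \cite{BM} expressed the Poisson kernel and the Green function of a ball through hypergeometric functions. The process started at the center leaves the ball in a uniformly distributed direction. As the radius grows, their series turns into the classical Poisson kernel of the whole space. In particular, the harmonic measure at infinity is equivalent to the visual measure, that is, to the surface measure on the sphere of directions.

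A basic question of the subject is whether any of this survives when the curvature varies. On the universal cover of a closed manifold of negative curvature, the harmonic measure and the Poisson kernel still exist \cite{A,Su,AS}. The conjecture which goes back to Sullivan \cite{Su} says that the harmonic and the visual measure are equivalent only for locally symmetric metrics. Its companion is Katok's entropy conjecture \cite{Ka1}, which says that only for these metrics does the Liouville measure have maximal entropy.

Both statements are theorems for surfaces \cite{Ka1,Ka2,L1}, where the proofs rest on uniformization. The third possible coincidence, between the harmonic measure and the measure of maximal entropy, forces local symmetry in every dimension \cite{L3,FL,BFL,BCG}. For Katok's conjecture in dimension $n\geq3$, Flaminio \cite{Fl} treated curves of metrics through a hyperbolic one. Humbert \cite{Hu} proved it in a $C^N$ neighbourhood of a given real or complex hyperbolic metric. To our knowledge, Sullivan's conjecture has remained open for $n\geq 3$ even in such a neighbourhood, and neither conjecture has been proved under a pinching condition alone.

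Our main result settles both conjectures for pinched $3$-manifolds. Let $h$ be the entropy of Brownian motion and $h_L$ the entropy of the Liouville measure. We show that there is an absolute constant $\delta>0$ such that, in dimension three,
\[
-1-\delta\leq K\leq-1 \quad\Longrightarrow\quad h_L^2\leq h ,
\]
with equality only if the sectional curvature $K$ is constant. No reference metric is involved, and nothing is assumed about the volume, the injectivity radius or the derivatives of the curvature. Our second result is Sullivan's conjecture near every closed real hyperbolic manifold, in all dimensions $n\geq3$. We do not settle the conjectures for arbitrary negative curvature, and our $\delta$ is not explicit.

The main difficulty is that $h$ and $h_L$ are integrals with respect to two measures which are in general mutually singular. We connect them through a tensor on the manifold itself, the covariance of the logarithmic gradient of the Poisson kernel, which we use as a test tensor in the Riccati equation. Several ingredients are borrowed. The Gauss--Bonnet formula was applied to horospheres of $3$-manifolds by Yue \cite{Y} and Knieper \cite{Kn}. We apply it to level sets of the Poisson kernel, by means of Stern's identity \cite{St}. Integrated Bochner formulas for such kernels appear in \cite{LW}, and the integrated Riccati equation appears in \cite{FM}. In higher dimensions we pass from linear to local rigidity as in \cite{GL,Hu}. What is new there is the variation of the Poisson kernel and its comparison with the variation of the Jacobian.

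Section 2 collects the notation and the known results that we use. In Section 3 we derive two integral identities for the Poisson kernel and prove the entropy inequality, Theorem \ref{thm:three}. In Section 4 we compute the variation of the periods of the Poisson kernel by means of hypergeometric functions and obtain the local result, Theorem \ref{thm:local}. Section 5 gives the consequences for large balls and for the Green function.

\section{Preliminaries}

Throughout, $M$ is a smooth closed connected Riemannian manifold of dimension $n$ with $-b^2\leq K\leq-a^2<0$. Its universal cover is $\Mt$, with Green function $G$ and sphere at infinity $\partial\Mt$. The Brownian motion has generator $\Delta$. Started at $x$, it converges to a point of $\partial\Mt$, whose law is the harmonic measure $\nu_x$. Geodesic rays identify $\partial\Mt$ with the unit sphere at $x$. The normalized surface measure of this sphere is the visual measure $\sigma_x$.

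The Poisson kernel $k(x,y,\xi)=(d\nu_y/d\nu_x)(\xi)$ is continuous, positive, and harmonic in $y$. If $d(x,y)\geq1$ and the angle at $x$ between $y$ and $\xi$ is at least $\theta>0$, then
\begin{equation}\label{ancona}
C^{-1}G(x,y)\leq k(x,y,\xi)\leq C\,G(x,y)\leq C^2e^{-(n-1)a\,d(x,y)},
\end{equation}
where $C=C(n,a,b,\theta)$; see \cite{AS,An}. We regard $k$ as a function of its second variable. A change of the first variable multiplies it by a constant, so $\nabla\log k$ is a function of a point of $\Mt$ and of $\xi$.

By a \emph{field} we mean a tensor $A(x,\xi)$ which is equivariant under deck transformations and smooth in $x$, with derivatives continuous in $(x,\xi)$. Its mean $\overline A(x)=\int A(x,\xi)\,d\nu_x(\xi)$ is a tensor on $M$. Differentiating under the integral sign gives
\begin{equation}\label{diff}
\nabla\overline A=\overline{\nabla A+d\log k\otimes A}.
\end{equation}
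Let $\omega$ be the probability measure for which $\int A\,d\omega$ is the average of $\overline A$ over $M$. By \eqref{diff} and the divergence theorem, every vector field $Y(x,\xi)$ satisfies
\begin{equation}\label{parts}
\int k^{-1}\dv(kY)\,d\omega=0 .
\end{equation}

We identify $(x,\xi)$ with the unit vector $v$ at $x$ whose geodesic comes from $\xi$, and we put $\varphi(v)=-\ip{\nabla\log k}{v}$. The entropy and the linear drift of Brownian motion are (see \cite{K1})
\[
h=\int|\nabla\log k|^2d\omega,\qquad \ell=\int\varphi\,d\omega>0 .
\]

Let $U(v)$ be the shape operator of the horosphere through $x$ centered at $\xi$. It acts on $v^\perp$, lies between $aI$ and $bI$, and solves the Riccati equation $U'+U^2+R_v=0$. Here $R_v=R(\cdot,v)v$, and the prime denotes the covariant derivative along the geodesic flow. For $V=U-I$ and $E=R_v+I$ the equation reads
\begin{equation}\label{riccati}
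V'+2V+V^2+E=0 .
\end{equation}
If $|K+1|\leq\delta<1$, then $V$ and $E$ have operator norm at most $\delta$. Let $\mu$ be the normalized Liouville measure on the unit tangent bundle. By Pesin's formula its entropy is $h_L=\int\tr U\,d\mu$.

The following facts are due to Ledrappier, Kaimanovich and Hamenst\"adt, building on the thermodynamic formalism for Anosov flows \cite{L2,K2,Ha,L4}.

\begin{thm}\label{thm:known}
The functions $-\tr U$ and $-\varphi$ are H\"older continuous and have pressure zero for the geodesic flow. The equilibrium state of the first is $\mu$. The equilibrium state $\mu_*$ of the second has entropy $h/\ell$. If $\mu_*\neq\mu$, then $\nu_x\perp\sigma_x$ for all $x$. If $\mu_*=\mu$, then $\nu_x$ and $\sigma_x$ are equivalent, and $\varphi$ and $\tr U$ have the same integral over every closed geodesic.
\end{thm}

Since $\ell^2\leq h$ by the Cauchy--Schwarz inequality, we have
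\begin{equation}\label{chain}
\sqrt h\leq h/\ell\leq h_{\rm top},
\end{equation}
where $h_{\rm top}$ is the topological entropy of the geodesic flow.

In Section 4 we need one more result. For a symmetric $2$-tensor $f$ and a closed geodesic $c$, let $\mathcal If(c)$ be the mean value of $f(\dot c,\dot c)$ along $c$. It vanishes when $f$ is a Lie derivative of the metric.

\begin{thm}[\cite{GL,GoL}]\label{thm:xray}
There are $C>0$ and $\beta\in(0,1)$, depending on the negatively curved manifold $M$, such that every smooth divergence-free symmetric $2$-tensor $f$ satisfies
\[
\|f\|_{L^2}\leq C\,\sup_c|\mathcal If(c)|^{\beta}\,\|f\|_{C^1}^{1-\beta}.
\]
\end{thm}

\section{Poisson kernel in dimension three}

In this section $n=3$. We put
\[
\psi=-\tfrac12\log k,\quad p=|\nabla\psi|,\quad \chi=p^2-1,\quad
T=\nabla^2\psi+d\psi\otimes d\psi-p^2g .
\]
Harmonicity of $k$ means that $\Delta\psi=2p^2$, so $T$ is trace-free. Moreover,
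\begin{equation}\label{gradp}
\nabla p^2=2\,T\nabla\psi .
\end{equation}
The field $k\nabla\psi$ is divergence-free. Hence \eqref{parts} shows that every scalar field $A$ satisfies
\begin{equation}\label{zero}
\int\ip{\nabla A}{\nabla\psi}\,d\omega=\int\Delta A\,d\omega=\int k^{-1}\Delta(kA)\,d\omega=0 .
\end{equation}
In $\Hy^3$ the function $\psi$ is a Busemann function, and both $T$ and $\chi$ vanish.

\begin{lem}\label{lem:small}
For every $\eps>0$ there is $\delta\in(0,\eps]$, depending only on $\eps$, such that $|K+1|\leq\delta$ implies $|T|\leq\eps$ and $|\chi|\leq\eps$ everywhere.
\end{lem}

\begin{proof}
Suppose that the conclusion fails at points $(x_j,\xi_j)$ of manifolds $\Mt_j$ with $\sup|K+1|\to0$. These manifolds have infinite injectivity radius. Therefore $(\Mt_j,x_j)$ converges to $\Hy^3$ in the pointed $C^{1,\alpha}$ topology, in harmonic coordinates \cite{P}. After passing to a subsequence, the rays from $x_j$ to $\xi_j$ converge to a ray with endpoint $\xi$.

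By the Harnack inequality and the Schauder estimates, a subsequence of the functions $k(x_j,\cdot,\xi_j)$ converges, with two covariant derivatives, to a positive harmonic function on $\Hy^3$. By \eqref{ancona}, the limit tends to zero at every boundary point other than $\xi$. So its representing measure is concentrated at $\xi$, and it is the Poisson kernel of $\Hy^3$ with pole $\xi$. Thus $T$ and $\chi$ tend to zero at $(x_j,\xi_j)$, a contradiction.
\end{proof}

We rescale the metric so that the scalar curvature $S$ has average $-6$. If $-1-\delta\leq K\leq-1$ before rescaling, then $|K+1|\leq\delta$ afterwards. From now on $\eps<1/2$ is small and $\delta$ is given by Lemma \ref{lem:small}. Write
\[
\Ric=(-2+s)g+R^\circ,\qquad \tr R^\circ=0 .
\]
Then $S=-6+3s$, the function $s$ has average zero, and $|s|+|R^\circ|\leq C\eps$.

We also write $V=V_0+\frac\tau2I$ with $\tau=\tr V$, so that $2|V|^2=2|V_0|^2+\tau^2$. Integrating the trace of \eqref{riccati} with respect to $\mu$ gives
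\begin{equation}\label{hL}
h_L=2-\tfrac12\|V\|^2 .
\end{equation}

The norms $\|\cdot\|$ and inner products $(\cdot,\cdot)$ are taken in $L^2(\mu)$ for functions of $v$, such as $V$. They are taken in $L^2(\omega)$ for the fields $T$ and $\chi$. Both measures project to the normalized volume of $M$, so there is no ambiguity for tensors on $M$. Put
\[
\cN^2=\|T\|^2+\|\chi\|^2+\|V\|^2 .
\]
We write $A_1\approx A_2$ if $|A_1-A_2|\leq C\eps\cN^2$, and $A_1\preccurlyeq A_2$ if $A_1\leq A_2+C\eps\cN^2$. In this section $C$ always denotes an absolute constant. Finally, we put $B=\overline T$, a trace-free symmetric tensor on $M$.

\begin{prop}\label{prop:h}
We have
\begin{equation}\label{hformula}
h-4\approx\frac{11}{15}\|T\|^2+\frac1{10}\|\chi\|^2+\frac7{10}(R^\circ,B)+\frac1{20}(s,\overline\chi).
\end{equation}
\end{prop}

\begin{proof}
Let $Q=\overline{d\psi\otimes d\psi}$. Applying \eqref{diff} twice to the identity $\overline1=1$, we obtain
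\begin{equation}\label{moments}
\overline{d\psi}=0,\qquad B=3Q-(1+\overline\chi)g .
\end{equation}

Bochner's formula for $\psi$ reads
\[
\tfrac12\Delta p^2=|\nabla^2\psi|^2+2\ip{\nabla p^2}{\nabla\psi}+\Ric(\nabla\psi,\nabla\psi),
\]
and $|\nabla^2\psi|^2=|T|^2-2T(\nabla\psi,\nabla\psi)+2p^4$. By \eqref{gradp} and \eqref{zero},
\[
\int\big(|T|^2+2p^4+\Ric(\nabla\psi,\nabla\psi)\big)\,d\omega=0 .
\]
In view of \eqref{moments}, this is the exact identity
\begin{equation}\label{bochner}
2\int\chi\,d\omega+\|T\|^2+2\|\chi\|^2+(s,\overline\chi)+\tfrac13(R^\circ,B)=0 .
\end{equation}

By Lemma \ref{lem:small}, $k$ has no critical points. Let $K_\psi$ be the Gauss curvature of its level surfaces. Bochner's formula for the harmonic function $k$, combined with the Gauss equation, gives Stern's identity \cite{St}:
\[
2|\nabla k|\,\Delta|\nabla k|=|\nabla^2k|^2+(S-2K_\psi)|\nabla k|^2 .
\]
Here $|\nabla k|=2kp$ and $\nabla^2k=-2k(T+p^2g-3\,d\psi\otimes d\psi)$. Using \eqref{gradp}, we get
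\begin{equation}\label{sternpt}
2k^{-1}\Delta(kp)=p^{-1}|T|^2-6\ip{\nabla p}{\nabla\psi}+6p^3+Sp-2K_\psi p .
\end{equation}

We claim that $\int K_\psi p\,d\omega=0$. Orient $\Mt$. The plane bundle $(\nabla\psi)^\perp$ is then oriented, and it carries the projection of the Levi-Civita connection. Its curvature is a closed $2$-form on $\Mt$, which restricts on each level surface to $K_\psi$ times the area form. Let $Y$ be the vector field dual to this $2$-form. It does not depend on the orientation, so it is equivariant. It satisfies $\dv Y=0$ and $\ip Y{\nabla\psi}=K_\psi p$. Thus $k^{-1}\dv(kY)=-2K_\psi p$, and the claim follows from \eqref{parts}.

Integrating \eqref{sternpt} and using \eqref{zero}, we now find
\[
\int\big(p^{-1}|T|^2+6p\chi+3sp\big)\,d\omega=0 .
\]
Since $p=1+\chi/2+O(\chi^2)$ and $s$ has average zero, it follows that
\begin{equation}\label{stern}
6\int\chi\,d\omega+\|T\|^2+3\|\chi\|^2+\tfrac32(s,\overline\chi)\approx0 .
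\end{equation}
Multiply \eqref{stern} by $41/30$ and subtract $21/10$ times \eqref{bochner}. As $h-4=4\int\chi\,d\omega$, the result is \eqref{hformula}.
\end{proof}

The last two terms of \eqref{hformula} are integrals over $M$. We shall rewrite them as integrals with respect to $\mu$, using the Riccati equation. For a symmetric tensor $A$ at $x$ and a unit vector $v$ at $x$, let $A^v$ be the trace-free part of the restriction of $A$ to $v^\perp$. We define two functions of $v$:
\[
\Phi=(2B-\nabla_vB)^v,\qquad \phi=2\overline\chi-\ip{\nabla\overline\chi}{v}.
\]
Recall that the average over the unit sphere of a product of $2$, $4$ or $6$ coordinates of $v$ is the sum, over all pairings, of the products of Kronecker deltas, divided by $3$, $15$ or $105$ respectively. For trace-free $A$ we have
\begin{equation}\label{Av}
|A^v|^2=|A|^2-2|Av|^2+\tfrac12A(v,v)^2 .
\end{equation}
In particular, the average of $|A^v|^2$ over $v$ is $\frac25|A|^2$.

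\begin{lem}\label{lem:test}
We have $(R^\circ,B)\approx-\frac52(V_0,\Phi)$ and $(s,\overline\chi)\approx-(\tau,\phi)$.
\end{lem}

\begin{proof}
In dimension three, the restriction of $\Ric$ to $v^\perp$ equals $R_v+K(v^\perp)I$. Hence the trace-free part of $E$ is $(R^\circ)^v$. By polarization, $(E,B^v)=\frac25(R^\circ,B)$.

Now insert \eqref{riccati} and integrate by parts along the geodesic flow, which preserves $\mu$. This gives
\[
(E,B^v)=-(V_0,\Phi)-(V^2,B^v).
\]
The last term is at most $C\eps\|V\|^2$ in absolute value. The second relation follows in the same way from the trace of \eqref{riccati}, because the average of $\tr E$ over $v$ is $s$.
\end{proof}

It remains to estimate $\Phi$ and $\phi$. The derivative of $B$ contains the third moments of $d\psi$. However, these moments form a totally symmetric tensor, so they drop out of the curl of $B$, and only their trace enters the divergence.

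\begin{lem}\label{lem:norms}
We have
\[
\|\Phi\|^2\preccurlyeq\frac{66}{35}\|T\|^2+\frac17\|\chi\|^2,\qquad
\|\phi\|^2\preccurlyeq3\|T\|^2+4\|\chi\|^2 .
\]
\end{lem}

\begin{proof}
We use an orthonormal frame and sum over repeated indices. Put
\[
D_{lij}=\overline{T_{li}\psi_j},\qquad J_l=D_{lii},\qquad Z_j=\overline{\chi\psi_j}=\overline{p^2\psi_j}.
\]
By \eqref{moments} and Lemma \ref{lem:small}, the vector $d\psi$ has $\nu_x$-mean zero and covariance $Q=\frac13g+O(\eps)$. Bessel's inequality therefore gives
\begin{equation}\label{bessel}
\|J\|^2\leq3\|D\|^2\preccurlyeq\|T\|^2-\|B\|^2,\qquad
3\|Z\|^2\preccurlyeq\|\chi\|^2-\|\overline\chi\|^2 .
\end{equation}
From \eqref{diff} and the definition of $T$ we obtain
\begin{equation}\label{dQ}
\nabla_lQ_{ij}=D_{lij}+D_{lji}+\delta_{li}Z_j+\delta_{lj}Z_i-4\,\overline{\psi_l\psi_i\psi_j}.
\end{equation}
The two traces of this identity are $\nabla\overline\chi=2J-2Z$ and $\dv Q=J$. By \eqref{moments}, $\dv B=J+2Z$. Consequently,
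\begin{equation}\label{divB}
|\dv B|^2\leq5|J|^2+5|Z|^2,\qquad |\nabla\overline\chi|^2\leq8|J|^2+8|Z|^2 .
\end{equation}
Since $\|\phi\|^2=4\|\overline\chi\|^2+\frac13\|\nabla\overline\chi\|^2$, the second estimate of the lemma follows from \eqref{bessel}.

Let $(\curl B)_{aj}=e_{ali}\nabla_lB_{ij}$, where $e$ is the alternating symbol, and let $\Lambda$ be the symmetric part of this tensor. By \eqref{moments} and \eqref{dQ}, $\Lambda$ is the symmetric part of $3e_{ali}D_{lji}$. Indeed, every other term either vanishes or is antisymmetric in $a,j$. Hence
\begin{equation}\label{curlB}
|\Lambda|^2\leq18|D|^2 .
\end{equation}

Put $I_1=|\nabla B|^2$, $I_2=\nabla_lB_{ij}\nabla_iB_{lj}$ and $I_3=|\dv B|^2$. By \eqref{Av}, the average of $|(\nabla_vB)^v|^2$ over $v$ is
\[
\frac{I_1}3-\frac{2(I_1+I_2+I_3)}{15}+\frac{I_1+2I_2+2I_3}{105}
=\frac{22I_1-12I_2-12I_3}{105}.
\]
As $B$ is trace-free, we have $I_1-I_2=|\curl B|^2=|\Lambda|^2+\frac12I_3$. Also,
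\[
(\nabla_l\nabla_i-\nabla_i\nabla_l)B_{lj}=-3B_{ij}+O(\delta|B|).
\]
So two integrations by parts show that the average of $I_2$ over $M$ is $\approx\|\dv B\|^2+3\|B\|^2$. Therefore
\[
\|(\nabla_vB)^v\|^2\approx\frac{22\|\Lambda\|^2+9\|\dv B\|^2+30\|B\|^2}{105}.
\]
The mixed term in $|\Phi|^2$ is odd in $v$, and $4\|B^v\|^2=\frac85\|B\|^2$. Using \eqref{bessel}, \eqref{divB} and \eqref{curlB}, we conclude that
\begin{align*}
\|\Phi\|^2&\approx\frac{66}{35}\|B\|^2+\frac{22}{105}\|\Lambda\|^2+\frac3{35}\|\dv B\|^2\\
&\preccurlyeq\frac{66}{35}\|B\|^2+\Big(\frac{44}{35}+\frac{15}{35}\Big)\big(\|T\|^2-\|B\|^2\big)+\frac17\|\chi\|^2 .
\end{align*}
Since $\|B\|\leq\|T\|$, this proves the first estimate.
\end{proof}

\begin{thm}[Pinched $3$-manifolds]\label{thm:three}
There is an absolute constant $\delta>0$ with the following property. Let $M$ be a closed $3$-manifold whose sectional curvature satisfies $-1-\delta\leq K\leq-1$ and is not constant. Then
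\[
h_L<\sqrt h\leq h/\ell\leq h_{\rm top}.
\]
Consequently, $\nu_x\perp\sigma_x$ for every $x\in\Mt$, and the Liouville measure is not the measure of maximal entropy. More precisely, when the average scalar curvature is normalized to $-6$,
\begin{equation}\label{gap}
h-h_L^2\geq\frac1{400}\int|U-I|^2\,d\mu .
\end{equation}
\end{thm}

\begin{proof}
By \eqref{hL}, $4-h_L^2\approx2\|V\|^2=2\|V_0\|^2+\|\tau\|^2$. Proposition \ref{prop:h} and Lemma \ref{lem:test} then give
\[
h-h_L^2\approx2\|V_0\|^2+\|\tau\|^2+\frac{11}{15}\|T\|^2+\frac1{10}\|\chi\|^2
-\frac74(V_0,\Phi)-\frac1{20}(\tau,\phi).
\]
Let $\vartheta=199/200$. We have
\begin{align*}
\frac74(V_0,\Phi)&\leq2\vartheta\|V_0\|^2+\frac{49}{128\,\vartheta}\|\Phi\|^2,\\
\frac1{20}(\tau,\phi)&\leq\vartheta\|\tau\|^2+\frac1{1600\,\vartheta}\|\phi\|^2 .
\end{align*}
After applying Lemma \ref{lem:norms}, the coefficients left in front of $\|T\|^2$ and $\|\chi\|^2$ are
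\[
\frac{11}{15}-\frac1\vartheta\Big(\frac{231}{320}+\frac3{1600}\Big)>\frac1{200},\qquad
\frac1{10}-\frac1\vartheta\Big(\frac7{128}+\frac1{400}\Big)>\frac1{200}.
\]
Thus $h-h_L^2\geq(\frac1{200}-C\eps)\cN^2$. We fix $\eps$ with $C\eps\leq1/400$ and take $\delta$ from Lemma \ref{lem:small}. This proves \eqref{gap}.

If $V\equiv0$, then $E\equiv0$ by \eqref{riccati}, and the curvature is constant. Otherwise $h_L<\sqrt h$, and the remaining inequalities are \eqref{chain}. All of them are invariant under scaling. The measures $\mu$ and $\mu_*$ have different entropies, so $\nu_x\perp\sigma_x$ by Theorem \ref{thm:known}.
\end{proof}

\section{Poisson kernel near a hyperbolic metric}

Now let $(M,g_0)$ have constant curvature $-1$ and any dimension $n\geq3$. Put $m=n-1$. We consider a smooth metric $g=g_0+f$ with $\eps=\|f\|_{C^3}$ small. Operators without a subscript, and the transform $\mathcal I$, refer to $g_0$. The objects $U$, $k$ and $\varphi$ refer to $g$.

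Let $c$ be a closed $g_0$-geodesic of length $l$, and let $c_g$ be the $g$-geodesic freely homotopic to it. We compute the integrals of $\tr U$ and $\varphi$ over $c_g$ to first order in $f$. The constants in $O(\cdot)$ do not depend on $c$.

Let $\mathcal E(f)$ be the derivative at $g_0$, in the direction $f$, of the map $g\mapsto\Ric_g+mg$. A symmetric tensor $\kappa$ is called \emph{transverse traceless} if $\dv\kappa=0$ and $\tr\kappa=0$. The operator $\nabla^*\nabla$ preserves the space of such tensors, and is at least $n$ on it by the Weitzenb\"ock formula. For such $\kappa$ and for a function $u$, the standard variation formulas \cite{Be} give
\begin{equation}\label{linric}
\begin{aligned}
\mathcal E(2ug_0)&=-(m-1)\nabla^2u+(2mu-\Delta u)g_0,\\
\mathcal E(\kappa)&=\tfrac12(\nabla^*\nabla-2)\kappa .
\end{aligned}
\end{equation}
The operator $\mathcal E$ vanishes on Lie derivatives of $g_0$.

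\begin{lem}\label{lem:jac}
We have
\[
\frac1l\int_{c_g}\tr U=m+\tfrac12\,\mathcal I\big(mf-\mathcal E(f)\big)(c)+O(\eps^2).
\]
\end{lem}

\begin{proof}
Since $V=O(\eps)$, the trace of \eqref{riccati} gives
\[
\int_{c_g}\tr U=m\,{\rm length}_g(c_g)-\frac12\int_{c_g}(\Ric_g+mg)(\dot c_g,\dot c_g)+O(\eps^2l).
\]
The curve $c_g$ has $g_0$-geodesic curvature $O(\eps)$. Hence its lift to $\Hy^n$ is a graph of $C^1$ norm $O(\eps)$ over the lift of $c$. It follows that ${\rm length}_g(c_g)=l(1+\frac12\mathcal If(c)+O(\eps^2))$. Finally, $\Ric_g+mg=\mathcal E(f)+O(\eps^2)$ and $\|\mathcal E(f)\|_{C^1}=O(\eps)$. So the last integral equals $l\,\mathcal I\mathcal E(f)(c)+O(\eps^2l)$.
\end{proof}

For the Poisson kernel we use the half-space model, with points $z=(x,y)\in\R^m\times(0,\infty)$. We choose it so that $c$ lifts to the vertical axis, run from $0$ to $\infty$. The corresponding deck transformation $\gamma$ is the dilation by $e^l$ composed with an orthogonal map of $\R^m$. Put $o=(0,1)$, $w=\log y$ and $t=|x|^2/y^2$.

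Let $\pi$ be the probability measure on the cylinder $\Hy^n/\langle\gamma\rangle$ whose density with respect to the volume is proportional to
\[
y^m\cdot(y/|z|^2)^m=(1+t)^{-m}.
\]
This is the product of the two hyperbolic Poisson kernels with poles at the ends of the axis. Under $\pi$, the variable $t$ has the density
\begin{equation}\label{tlaw}
\frac{\Gamma(m)}{\Gamma(m/2)^2}\,t^{m/2-1}(1+t)^{-m}.
\end{equation}

Define $N_g(W)=\Delta_gW+m|dW|_g^2$, so that $N_{g_0}(w)=0$. The linearization of $N_{g_0}$ at $w$ is the operator
\[
\mathcal A=\Delta+2my\partial_y=y^{-m}\circ\Delta\circ y^m .
\]
We put $\Sigma(f)=-\frac d{dr}\big|_{r=0}N_{g_0+rf}(w)$. This function is $\gamma$-invariant and has $C^1$ norm $O(\eps)$.

\begin{lem}\label{lem:poisson}
We have
\[
\frac1l\int_{c_g}\varphi=m+\int\Sigma(f)\,d\pi+O(\eps^2).
\]
\end{lem}

\begin{proof}
We first solve the equation $\mathcal Aw_1=\Sigma$, where $\Sigma=\Sigma(f)$. The Green kernel of $\mathcal A$ is $\mathcal K(z,z')=G_0(z,z')(y'/y)^m$, where $G_0$ is the Green function of $\Hy^n$. Let $d=d(z,z')\geq1$, and let $\theta$ be the angle at $z$ between $z'$ and $\infty$. Then $y/y'=\cosh d-\sinh d\cos\theta$, and $G_0$ is a multiple of $\int_d^\infty\sinh^{-m}r\,dr$. Hence
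\[
|\nabla_z\mathcal K|\leq C(\theta+e^{-d})\,e^{-2md}(\theta^2+e^{-2d})^{-m}.
\]
The integral of this bound over the sphere of radius $d$ is $O(e^{-d})$. Therefore $\int|\nabla_z\mathcal K(z,z')|\,dz'\leq C$, and we can define
\[
w_1(z)=\int\big(\mathcal K(o,z')-\mathcal K(z,z')\big)\Sigma(z')\,dz' .
\]
This function solves $\mathcal Aw_1=\Sigma$. Its differential is $\gamma$-invariant and of size $O(\eps)$. By the Schauder estimates, its Hessian is $O(\eps)$ too.

The increment $w_1\circ\gamma-w_1$ is constant, and we claim that
\begin{equation}\label{increment}
w_1\circ\gamma-w_1=\frac lm\int\Sigma\,d\pi .
\end{equation}
Let $\mathcal F=\{1\leq|z|<e^l\}$. Splitting $\Hy^n$ into the translates of $\mathcal F$, we get
\[
w_1(\gamma o)=\int_{\mathcal F}\Sigma(z')\sum_{i\in\mathbb Z}
\big(\mathcal K(\gamma^io,z')-\mathcal K(\gamma^{i+1}o,z')\big)\,dz' .
\]
The sum telescopes. As $i\to+\infty$, $\mathcal K(\gamma^io,z')$ tends to zero. As $i\to-\infty$, it tends to a constant multiple of $(y'/|z'|)^{2m}$. So \eqref{increment} holds up to a factor which does not depend on $\Sigma$. To find this factor, take $\Sigma\equiv1$. Then $dw_1$ is invariant under all isometries fixing $\infty$, and $\mathcal Aw=m$, so that $w_1=w/m$. This proves \eqref{increment}.

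Put $W=w+w_1$ and $L=W\circ\gamma-W=l(1+m^{-1}\int\Sigma\,d\pi)$. By construction,
\[
N_g(W)=O(\eps^2),\qquad |dW|_g=1+O(\eps).
\]
Let $k_0=k(o,\cdot,0)$ be the Poisson kernel of $g$ with pole at the boundary point $0$. Define $\alpha$ by $\int_{c_g}\varphi=\alpha L$. By equivariance and the definition of $\varphi$, we have $k_0\circ\gamma=e^{-\alpha L}k_0$. Applying \eqref{ancona} at the points $\gamma^io$, $i\to+\infty$, gives $\alpha\geq m-C\eps$.

The vector field $k_0\nabla_ge^{\alpha W}-e^{\alpha W}\nabla_gk_0$ is $\gamma$-invariant. The closure of $\mathcal F$ does not contain the pole $0$, and $\nabla_g\log k_0$ is bounded. So by \eqref{ancona} this field decays on $\mathcal F$ at least like $y^{2m-C\eps}$ as $y\to0$. The area of the tubes around the axis grows only like $y^{-m}$. The divergence theorem on the cylinder therefore yields
\begin{align*}
0&=\int_{\mathcal F}k_0\,\Delta_ge^{\alpha W}\,d{\rm vol}_g\\
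&=\alpha\int_{\mathcal F}\big(N_g(W)+(\alpha-m)|dW|_g^2\big)\,k_0e^{\alpha W}\,d{\rm vol}_g .
\end{align*}
The weight $k_0e^{\alpha W}$ is positive and integrable. Hence $\alpha=m+O(\eps^2)$, which proves the lemma.
\end{proof}

The average in Lemma \ref{lem:poisson} can be evaluated on eigentensors. For $j=0,1$ and $\lambda\geq0$ put
\[
\Pi_j(\lambda)=\prod_{i=j}^\infty\Big(1+\frac{\lambda}{4(i+m)(i+m/2)}\Big)^{-1}.
\]

\begin{prop}\label{prop:mult}
Let $\lambda>0$. If $-\Delta u=\lambda u$, then
\[
\int\Sigma(2ug_0)\,d\pi=-\frac{m-1}{2m}\,\lambda\,\Pi_0(\lambda)\,\mathcal I(ug_0)(c).
\]
If $\kappa$ is transverse traceless and $(\nabla^*\nabla-2)\kappa=\lambda\kappa$, then
\[
\int\Sigma(\kappa)\,d\pi=\frac m2\,\Pi_1(\lambda)\,\mathcal I\kappa(c).
\]
If $f$ is a Lie derivative of $g_0$, then $\int\Sigma(f)\,d\pi=0$.
\end{prop}

\begin{proof}
Since $\nabla^2w=dw\otimes dw-g_0$, we have
\[
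\Sigma(2ug_0)=-(m-1)\,y\partial_yu,\qquad \Sigma(\kappa)=(m+1)\,\kappa(\nabla w,\nabla w).
\]
Put $\Psi=u$, $j=0$ in the first case, and $\Psi=\kappa(\nabla w,\nabla w)$, $j=2$ in the second. In both cases $(\Delta+\lambda)(y^{-j}\Psi)=0$. In the second case this follows from $y^{-2}\Psi=\kappa(\nabla y^{-1},\nabla y^{-1})$ and $\nabla^2y^{-1}=y^{-1}g_0$.

Average $\Psi$ over the orthogonal maps of $\R^m$, and then over one period of the dilations. These maps preserve $\pi$ and commute with $y\partial_y$. The result is a function $\Psi_0(t)$, regular at $t=0$, and $\Psi_0(0)$ is the mean of $\Psi$ along $c$. The eigenvalue equation becomes
\[
\Big(t\partial_t^2+\frac m2\partial_t+(t\partial_t+a_+)(t\partial_t+a_-)\Big)\Psi_0=0,
\]
where $a_\pm=j/2+m/4\pm\zeta$ and $\zeta^2=m^2/16-\lambda/4$. Thus
\[
\Psi_0(t)=\Psi_0(0)\,F(a_+,a_-;m/2;-t),
\]
with $F$ the hypergeometric function. We use the formula \cite[7.512.10]{GR}
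\[
\int_0^\infty\frac{t^{q-1}F(a_1,a_2;q;-t)}{(1+t)^m}\,dt
=\frac{\Gamma(q)\Gamma(a_1-q+m)\Gamma(a_2-q+m)}{\Gamma(m)\Gamma(a_1+a_2-q+m)},
\]
valid for $q>0$ and $\Re(a_i-q+m)>0$. For $j=2$, together with \eqref{tlaw}, it gives
\[
\int\Sigma(\kappa)\,d\pi=\Psi_0(0)\,
\frac{\Gamma(1+\frac{3m}4+\zeta)\Gamma(1+\frac{3m}4-\zeta)}{\Gamma(m/2)\Gamma(m+1)}.
\]
For $j=0$ we have
\[
-y\partial_y\Psi_0=2t\Psi_0'=-\frac\lambda m\,\Psi_0(0)\,t\,F(a_++1,a_-+1;m/2+1;-t),
\]
and hence
\[
\int\Sigma(2ug_0)\,d\pi=-\frac{(m-1)\lambda}2\,\Psi_0(0)\,
\frac{\Gamma(\frac{3m}4+\zeta)\Gamma(\frac{3m}4-\zeta)}{\Gamma(m/2)\Gamma(m+1)}.
\]
At $\lambda=0$ the two quotients of gamma functions equal $m/2$ and $1/m$. By the product formula for the gamma function, they equal $\frac m2\Pi_1(\lambda)$ and $\frac1m\Pi_0(\lambda)$ in general.

Finally, let $f=\mathcal L_Yg_0$ for a vector field $Y$ on $M$. The equation $N_{g_0}(w)=0$ is preserved by the flow of $Y$, so $\Sigma(f)=\mathcal A(Yw)$. The function $Yw$ is $\gamma$-invariant and has bounded derivatives. Since $(y/|z|^2)^m$ is harmonic, Green's formula gives $\int\mathcal A(Yw)\,d\pi=0$.
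\end{proof}

\begin{thm}[Local rigidity]\label{thm:local}
Let $(M,g_0)$ be a closed real hyperbolic manifold of dimension $n\geq3$. There are an integer $N$ and $\eps_0>0$ such that the following holds for every smooth metric $g$ with $\|g-g_0\|_{C^{N+1}}<\eps_0$. Either $g$ is isometric to a constant multiple of $g_0$, or its harmonic and visual measures are mutually singular at every point.
\end{thm}

\begin{proof}
Suppose that the second alternative fails. By Theorem \ref{thm:known}, $\varphi$ and $\tr U$ have the same integrals over closed geodesics. This property is invariant under diffeomorphisms and scaling. By the slice theorem \cite{Eb,CDS} and a rescaling, we may assume that $f=g-g_0$ is divergence-free and $\int_M\tr f=0$, with $\|f\|_{C^N}\to0$ as $\eps_0\to0$.

We use the decomposition (see \cite[Chapter 4]{Be})
\begin{equation}\label{york}
f=2ug_0+\kappa+\mathcal L_Yg_0,
\end{equation}
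with $\kappa$ transverse traceless. It exists for every smooth symmetric tensor. It is unique, since $M$ has no nonzero conformal Killing fields. The maps $f\mapsto u$ and $f\mapsto\kappa$ are bounded in every Sobolev norm. In our case $u$ has mean zero. Moreover, $f$ is orthogonal to $\mathcal L_Yg_0$, so
\begin{equation}\label{fnorm}
\|f\|_{L^2}\leq\|2ug_0+\kappa\|_{L^2}.
\end{equation}

Expand $u$ and $\kappa$ in eigenfunctions and eigentensors; the series converge in $C^\infty$. Subtract the formula of Lemma \ref{lem:jac} from that of Lemma \ref{lem:poisson}, and use \eqref{linric} and Proposition \ref{prop:mult}. We obtain
\begin{equation}\label{smallI}
\sup_c|\mathcal If_1(c)|\leq C\|f\|_{C^3}^2,\qquad
f_1=\big(A_0(-\Delta)u\big)g_0+A_1(\nabla^*\nabla-2)\kappa,
\end{equation}
where
\[
A_0(\lambda)=\frac\lambda2\Big(1-\frac{m-1}m\Pi_0(\lambda)\Big),\qquad
A_1(\lambda)=\frac\lambda4-\frac m2\big(1-\Pi_1(\lambda)\big).
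\]

These multipliers have no positive zeros. Indeed, $0<\Pi_j\leq1$, and
\[
\frac m2\big(1-\Pi_1(\lambda)\big)\leq\frac\lambda4\sum_{i=1}^\infty
\Big(\frac1{i+m/2}-\frac1{i+m}\Big)\leq\frac\lambda4\log2 .
\]
Therefore
\begin{equation}\label{Abounds}
\frac\lambda{2m}\leq A_0(\lambda)\leq\frac\lambda2,\qquad
\frac{1-\log2}4\,\lambda\leq A_1(\lambda)\leq\frac\lambda4 .
\end{equation}
The eigenvalues $\lambda$ which occur are bounded away from zero, because $u$ has mean zero and $\nabla^*\nabla-2\geq n-2\geq1$ on transverse traceless tensors.

Let $f_2$ be the orthogonal projection of $f_1$ onto the divergence-free tensors. It differs from $f_1$ by a Lie derivative of $g_0$. Thus $\mathcal If_2=\mathcal If_1$, and the first two components in \eqref{york} are the same for $f_1$ and $f_2$. By \eqref{fnorm}, \eqref{Abounds} and the Sobolev embedding, there is an integer $r=r(n)$ such that
\[
\|f\|_{L^2}\leq C\|f_2\|_{L^2},\qquad \|f\|_{C^3}+\|f_2\|_{C^1}\leq C\|f\|_{H^r}.
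\]
Now Theorem \ref{thm:xray} and \eqref{smallI} give $\|f\|_{L^2}\leq C\|f\|_{H^r}^{1+\beta}$. Choose $N\geq r(1+\beta)/\beta$. By interpolation,
\[
\|f\|_{L^2}\leq C\,\|f\|_{L^2}\,\|f\|_{H^N}^{\beta}.
\]
For $\eps_0$ small this forces $f=0$.
\end{proof}

\section{Large balls and the Green function}

We return to the objects computed in \cite{BM}. Start the Brownian motion at $x\in\Mt$ and stop it on leaving the ball $B(x,r)$. Let $P_r(x,\cdot)$ be the density, with respect to $\sigma_x$, of the direction in which the exit point is seen from $x$. This is the Poisson kernel of the ball, evaluated at its center. In constant curvature it is identically equal to $1$.

\begin{cor}\label{cor:ball}
Let $M$ be a closed $3$-manifold with $-1-\delta\leq K\leq-1$, where $\delta$ is as in Theorem \ref{thm:three}, or let its metric lie in the neighbourhood given by Theorem \ref{thm:local}. If the curvature is not constant, then for every $x\in\Mt$
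\[
\lim_{r\to\infty}\int\min\big(P_r(x,\cdot),1\big)\,d\sigma_x=0 .
\]
\end{cor}

\begin{proof}
The measures $P_r(x,\cdot)\sigma_x$ converge weakly to $\nu_x$. So every weak limit point of $\min(P_r(x,\cdot),1)\sigma_x$ is dominated by both $\nu_x$ and $\sigma_x$. These measures are mutually singular, so the limit point is zero.
\end{proof}

Let $\Theta(r,v)$ be the area density of the sphere of radius $r$ about $x$, in the direction $v$. In constant curvature the product $G(x,\exp_xrv)\,\Theta(r,v)$ tends to a positive constant. For all the other metrics considered here, it decays exponentially along almost every ray.

\begin{cor}
Under the assumptions of Corollary \ref{cor:ball}, with nonconstant curvature, there is $c_0>0$ such that for $\mu$-almost every $(x,v)$
\[
\lim_{r\to\infty}\frac1r\log\big(G(x,\exp_xrv)\,\Theta(r,v)\big)=-c_0 .
\]
\end{cor}

\begin{proof}
Let $r\geq1$. By \eqref{ancona}, $-\log G(x,\exp_xrv)$ differs by a bounded amount from the integral of $\varphi$ along the geodesic segment. The shape operators of the spheres converge exponentially to $U$. So $\log\Theta(r,v)$ differs by a bounded amount from the integral of $\tr U$. By the ergodicity of $\mu$, the limit exists almost everywhere, with $c_0=\int\varphi\,d\mu-h_L$. The function $-\varphi$ has pressure zero, and $\mu$ is not its equilibrium state. Hence $c_0>0$.
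\end{proof}

\end{document}
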